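\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Regularity of long chains of gaps between primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p_n$ be the $n$-th prime. Assuming the Riemann hypothesis, Selberg proved that almost all intervals $(x,x+h]$ contain $(1+o(1))h/\log x$ primes once $h/\log^2x\to\infty$. Without hypotheses, this is known only when $h$ is at least a fixed power of $x$. We prove unconditionally, in the whole of Selberg's range, that the primes are evenly spread within almost all such intervals: their density does not change when $h$ is multiplied by a constant, or even by $(h/\log^2x)^{o(1)}$. In particular
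\[ p_{n+2k}-p_{n+k}\sim p_{n+k}-p_n \]
for almost all $n$, for any regularly growing $k=k(n)$ with $k/\log n\to\infty$. Here ``almost all'' refers to logarithmic density. The main tool is a bilinear estimate which loses no logarithms and does not require either factor to be small.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $p_1<p_2<\cdots$ for the primes, and for $k\ge1$ let
\[ M_k(n):=\frac{p_{n+k}-p_n}{k} \]
be the mean size of the chain of $k$ gaps that starts at $p_n$. Short chains can be very far from average. Ford, Maynard and Tao \cite{FMT} found, for each fixed $k$, chains of $k$ gaps below $X$ in which every gap is
\[ \gg \frac1{k^2}\,\frac{\log X\log_2X\log_4X}{\log_3X}, \]
where $\log_j$ is the $j$-fold logarithm. For $k=1$ the record is now $\log X(\log_2X)^2\log_4X/(\log_3X)^2$, due to OpenAI \cite{OAI}.

This paper concerns the opposite question: how long must a typical chain be before its large and small gaps balance out? It is convenient to introduce the normalized density
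\[ D(x,u):=\frac{\log x}{u}\bigl(\pi(x+u)-\pi(x)\bigr). \]
On the Riemann hypothesis, Selberg \cite{Se} showed that $D(x,h(x))\to1$ for almost all $x$ when $h(x)/\log^2x\to\infty$. This corresponds to chains with $k/\log n\to\infty$. Unconditionally, the same conclusion holds for $h\ge x^{1/6+\eps}$ by the zero density estimate of Huxley \cite{Hu}, and for $h\ge x^{2/15+\eps}$ by that of Guth and Maynard \cite{GM}. It is open for $h=x^{\eps}$, let alone for powers of $\log x$.

Selberg's theorem contains two assertions: that $D(x,u)$ is essentially independent of $u$, and that its value is $1$. Our main results give the first assertion, for lengths near any prescribed one, in Selberg's full range and without any hypothesis. We begin with the statement for chains.

\begin{thm}\label{chain}
Let $\kappa(t)$ be a positive function such that, for large $t$, $\kappa(t)$ is non-decreasing and $\kappa(t)/t^{1/4}$ is non-increasing. Suppose that $\kappa(t)/\log t\to\infty$. Fix $A\ge1$ and $\eps>0$. Then for all $n$ outside a set of logarithmic density zero,
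\[ \left|\frac{M_k(n)}{M_{k'}(n)}-1\right|\le\eps \qquad\text{for all integers } k,k'\in[\kappa(n),A\kappa(n)]. \]
\end{thm}

For example, take $k=\lfloor\log n\log_2n\rfloor$ and fix $m$. Then for almost all $n$ the primes $p_n,p_{n+k},\dots,p_{n+mk}$ form an arithmetic progression, up to errors negligible in comparison with its step.

Call a positive function $h$ \emph{regular} on an interval if $h(x)$ is non-decreasing and $h(x)/\sqrt x$ is non-increasing there. Theorem \ref{chain} is a consequence of the following statement about intervals.

\begin{thm}\label{main}
Let $h$ be regular on $[x_0,\infty)$, with $h(x)\le x^{1/3}$ and $h(x)/\log^2x\to\infty$. Suppose that
\[ h(x)\le H(x)\le h(x)\left(\frac{h(x)}{\log^2x}\right)^{o(1)}. \]
Then there is a set $E$ of logarithmic density zero such that
\[ \sup_{h(x)\le u\le H(x)}\bigl|D(x,u)-D(x,h(x))\bigr|\to0 \qquad (x\to\infty,\ x\notin E). \]
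\end{thm}

If $h\ge(\log x)^{2+\eps}$, one may take $H=h^{1+o(1)}$. A quantitative form, with effective constants, is given in Theorem \ref{quant} below. As a special case, large gaps are typically not isolated: if $x\notin E$ and $(x,x+h]$ contains no prime, then the far longer interval $(x,x+H]$ contains only $o(H/\log x)$ primes.

We also obtain the lower bound half of the Hardy--Littlewood conjecture for prime pairs, with the conjectured constant, on average over any prescribed window of differences.

\begin{cor}\label{pairs}
Let $h$ be as in Theorem \ref{main}, and fix $0<a<b$. Then
\[ \sum_{x_0<p\le X}\frac{\log p}{p\,h(p)}\sum_{ah(p)<p'-p\le bh(p)}\log p'\ \ge\ (b-a-o(1))\log X. \]
In particular, every non-negative real number is a limit of ratios $(p'-p)/h(p)$ with $p<p'$ prime and $p\to\infty$.
\end{cor}

The point of these results is that the scale $h$ is chosen in advance. For a given $X$, Plancherel's theorem and an upper bound sieve show that $D(x,2^i)$ and $D(x,2^{i+1})$ are close in mean square on $[X,2X]$ for all but boundedly many of the scales $\log X\le2^i\le X^{1/3}$. That argument gives no information about which scales are exceptional. Indeed, it applies equally to the set obtained by deleting the primes from alternate blocks of length $h$, and for this set Theorem \ref{main} is false. A similar difficulty occurs in Erd\H{o}s's conjecture that every non-negative number is a limit point of $(p_{n+1}-p_n)/\log p_n$. Pintz \cite{Pi}, building on Banks, Freiberg and Maynard \cite{BFM}, proved its analogue for almost all normalizing functions in a natural class. For the prescribed function $\log p_n$, Lau \cite{Lau} has recently proved it under the Elliott--Halberstam conjecture.

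We should be clear about what is not proved here. We do not show that the common value of the $D(x,u)$ is $1$, or even that it is positive for almost all $x$. We obtain logarithmic rather than natural density. The method stops at $\log^2x$, so it does not reach Erd\H{o}s's conjecture. Finally, we do not improve the lower bounds of \cite{FMT} or \cite{OAI}.

The idea of the proof is as follows. The primes differ from the integers free of small prime factors, which are well distributed in almost all short intervals, by a bilinear sum. Both factors in this sum may be much larger than $h$, so the usual Type II estimates are unavailable. Near $x=e^J$, the sum has a Dirichlet polynomial $\sum_{j+k=J}A_j(t)B_k(t)$, where $A_j$ and $B_k$ have lengths about $e^j$ and $e^k$. An irregularity at scale $h$ makes this polynomial large in mean square on the band $|t|\asymp e^J/h$. The Cauchy--Schwarz inequality, applied to blocks of $U$ consecutive values of $j$, transfers this largeness to the products $A_jB_k$ with $|j+k-J|\le U$. If the irregularity occurs for many $J$, a typical product $A_jB_k$ is therefore large on about $U$ different bands. For large $U$ this contradicts a mean value estimate which is sharp up to a constant factor.

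To our knowledge this transfer between scales is new. The other ingredients are familiar. The bilinear decomposition is a form of Ramar\'e's identity, which Matom\"aki and Radziwi\l\l{} \cite{MR} used to compare short and long averages of multiplicative functions; their argument needs small prime factors. Sieve bounds were used to remove logarithmic losses from mean values of sparse Dirichlet polynomials by Ter\"av\"ainen \cite{Te}, among others. Logarithmic averaging was used to move between scales, in a different way, by Tao \cite{Ta}.

\subsection{Notational conventions}

The letters $p,p'$ denote primes. The functions $\omega(n)$ and $\Omega(n)$ count the prime factors of $n$ without and with multiplicity. Constants implied by $O()$, $\ll$ and $\asymp$ are absolute.

The \emph{logarithmic measure} of a set $E\subset[1,\infty)$ is $\int_Edx/x$. We say that $E$ has \emph{logarithmic density zero} if $E\cap[1,X]$ has logarithmic measure $o(\log X)$. For sets of integers, the integral is replaced by $\sum1/n$.

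For an arithmetic function $f$, and for a finite measure $\mu$ on $\R$, we denote short averages by
\[ f[x,u]:=\frac1u\sum_{x<n\le x+u}f(n),\qquad \mu_\delta(v):=\frac{\mu((v,v+\delta])}{\delta}. \]

\section{Rough numbers}

Given $z\ge2$, call a positive integer \emph{rough} if it has no prime factor $p\le z$. Let $R$ be the indicator function of the rough numbers, and put
\[ V:=\prod_{p\le z}\Bigl(1-\frac1p\Bigr)\asymp\frac1{\log z}. \]
The only sieve result that we need is the following.

\begin{lem}[Fundamental lemma]\label{fund}
Let $z\ge2$. From the integers in an interval of length $N$, remove $\nu(p)\le2$ residue classes modulo each prime $p\le z$. For any $t\ge1$, the number of integers remaining is
\begin{equation}\label{fund-asym}
(1+O(e^{-t}))\,N\prod_{p\le z}\Bigl(1-\frac{\nu(p)}p\Bigr)+O(z^{2t}).
\end{equation}
If $z\le N$, this number is
\begin{equation}\label{fund-upper}
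\ll N\prod_{p\le z}\Bigl(1-\frac{\nu(p)}p\Bigr).
\end{equation}
\end{lem}

\begin{proof}
If $\nu(2)=2$, nothing remains. Otherwise apply \cite[Theorem 18.11]{Ko}, noting that the remainder term for the modulus $d$ is $O(d)$.
\end{proof}

It follows in a standard way that rough numbers are well distributed in almost all short intervals. Much more precise results are known; see \cite{Go}.

\begin{lem}\label{rough}
Let $X$ be large, let $z=X^{1/\sigma}\ge2$ with $\sigma\ge8$, and let $1\le u\le X^{2/3}$. Then
\[ \frac1X\int_X^{10X}\bigl|R[x,u]-V\bigr|^2\,dx\ll\frac Vu+e^{-\sigma/8}V^2. \]
\end{lem}

\begin{proof}
Put $\xi:=e^{-\sigma/8}$. As $z\ge2$, we have $\xi\ge X^{-1/5}$. We use \eqref{fund-asym} with $t=\sigma/8$, so that the last error term there is $O(X^{1/4})=O(\xi XV^2)$. Note also that $u/X\le\xi$. First,
\[ \int_X^{10X}R[x,u]\,dx\ge\sum_{X+u<n\le10X}R(n)=(1+O(\xi))\,9XV. \]
Next, the product in \eqref{fund-asym} for the pair $n,n+r$ is
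\[ V_2(r):=\prod_{p\le z}\Bigl(1-\frac2p+\frac{1_{p\mid r}}p\Bigr)=\sum_dc_d1_{d\mid r}, \]
where $c_d\ge0$ and $\sum_dc_d/d=V^2$. Hence $\sum_{1\le r\le y}V_2(r)\le yV^2$ for all $y>0$. Integrating in $y$ gives $2\sum_{1\le r\le u}(u-r)V_2(r)\le u^2V^2$. Therefore
\begin{align*}
\int_X^{10X}R[x,u]^2\,dx&\le\frac1{u^2}\sum_{X<n,n'\le10X+u}R(n)R(n')\max(u-|n-n'|,0)\\
&\le(1+O(\xi))\,9X\Bigl(\frac Vu+V^2\Bigr).
\end{align*}
Expanding the square in the statement completes the proof.
\end{proof}

Suppose that $h$ is as in Theorem \ref{main}. For large $X$ and $X\le x\le2X$, taking $z=X^{1/8}$, we have $D(x,h(x))\ll R[x,h(2X)]\log X$. Lemma \ref{rough} and a dyadic decomposition thus give
\begin{equation}\label{second}
\int_{x_0}^XD(x,h(x))^2\,\frac{dx}x\ll\log X
\end{equation}
for all sufficiently large $X$.

\section{Comparing intervals}

Here is the quantitative result behind the statements in the introduction.

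\begin{thm}[Comparing intervals]\label{quant}
Let $L,U$ be positive integers, let $w\ge1$, and put $\eta:=w/U$. Let $h$ be regular on $[e^L,e^{L+U}]$, and suppose that on this interval
\begin{equation}\label{hsize}
L^2e^{2U}\le h(x)\le x^{1/3}.
\end{equation}
Then the set of $x\in[e^L,e^{L+U}]$ for which
\[ \sup_{h(x)\le u\le e^wh(x)}\bigl|D(x,u)-D(x,h(x))\bigr|>\eta^{1/10} \]
has logarithmic measure $O(\eta^{1/10}U)$.
\end{thm}

In this section we assume Theorem \ref{quant} and deduce the other results from it.

\begin{proof}[Proof of Theorem \ref{main}]
Starting from a large integer $L_0$, define
\[ U_i:=\Bigl\lfloor\frac12\log\frac{h(e^{L_i})}{L_i^2}\Bigr\rfloor,\qquad L_{i+1}:=L_i+U_i. \]
Then $U_i\to\infty$, $U_i\le L_i/6$, and \eqref{hsize} holds on $[e^{L_i},e^{L_{i+1}}]$. By regularity, $h(x)/\log^2x\le e^{3U_i+2}$ on this interval. So $H\le e^{w_i}h$ there, for some $w_i\ge1$ with $w_i=o(U_i)$. Let $E$ be the union of the exceptional sets given by Theorem \ref{quant}. The $i$-th of them has logarithmic measure $o(L_{i+1}-L_i)$, and $L_{i+1}\le2L_i$, so $E$ has logarithmic density zero.
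\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Put $g(x):=\kappa(x/\log x)\log x$. For large $x$ this function is regular and at most $x^{1/3}$, and $g(x)/\log^2x\to\infty$. Fix a small $\theta>0$, and apply Theorem \ref{main} with
\[ h:=\theta^2g,\qquad H:=5Ag/\theta. \]
Write $d(x):=D(x,h(x))$. Call $x$ \emph{good} if $x\notin E$ and $\theta\le d(x)\le1/\theta$, and \emph{bad} otherwise. We have $d\le\theta d^2$ when $d>1/\theta$. So by \eqref{second}, together with the Cauchy--Schwarz inequality on $E$,
\begin{equation}\label{badx}
\int_{\substack{x_0\le x\le X\\ x\text{ bad}}}d(x)\,\frac{dx}x\ll(\theta+o(1))\log X.
\end{equation}

Call a large integer $n$ good if the interval $[p_n-h(p_n/2),p_n)$ contains a good $x$, and bad otherwise. For each $x$ in this interval we have $x<p_n\le x+h(x)$, so $p_n$ contributes $(\log x)/h(x)$ to $d(x)$. Hence each bad $n$ with $p_n\le X$ contributes $\gg(\log p_n)/p_n\asymp1/n$ to the left side of \eqref{badx}. The bad $n$ therefore have upper logarithmic density $O(\theta)$.

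Now let $n$ be large and good, let $x$ be a corresponding good point, and let $\kappa(n)\le k\le A\kappa(n)$. By the prime number theorem and the hypotheses on $\kappa$, we have $g(x)\sim\kappa(n)\log x$. The interval $(x,x+h(x)]$ contains $p_n$, and it contains $d(x)h(x)/\log x\le2\theta\kappa(n)$ primes in all. The interval $(x,x+H(x)]$ contains $(d(x)+o(1))H(x)/\log x\ge4A\kappa(n)$ primes. Thus $u:=p_{n+k}-x$ lies in $[h(x),H(x)]$, and
\[ k+O(\theta k)=\pi(x+u)-\pi(x)=(1+o(1))\frac{d(x)u}{\log x}. \]
Moreover $p_n-x\le\theta^2g(x)\ll\theta k(\log x)/d(x)$. It follows that
\[ M_k(n)=(1+O(\theta))\frac{\log x}{d(x)}, \]
and the main term does not depend on $k$. So for every sufficiently small $\theta$, the set of $n$ for which the conclusion of Theorem \ref{chain} fails has upper logarithmic density $O(\theta)$. Let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pairs}]
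Fix a small $\theta>0$, and apply Theorem \ref{main} to the range $\theta h(x)\le u\le bh(x)$. Put $d(x):=D(x,\theta h(x))$ and
\[ P(x):=\frac1{h(x)}\sum_{x+(a+2\theta)h(x)<p'\le x+bh(x)}\log p'. \]
For $x\notin E$ we have $P(x)\ge(b-a-2\theta)d(x)-o(1)$.

Given a large prime $p$, the $x$ with $x<p\le x+\theta h(x)$ form an interval of length $(1+o(1))\theta h(p)$, on which $h(x)\le h(p)\le(1+o(1))h(x)$. For these $x$, every $p'$ counted by $P(x)$ satisfies $ah(p)<p'-p\le bh(p)$. Up to a bounded error, the double sum in the corollary is thus at least
\[ (1+o(1))\int_{x_0}^{X/2}d(x)P(x)\,\frac{dx}x. \]
The same description of these intervals and Mertens' theorem give $\int_{x_0}^{X/2}d(x)\,dx/x\sim\log X$. By \eqref{second}, the set $E$ contributes $o(\log X)$ to this last integral. So by the Cauchy--Schwarz inequality, the integral of $d(x)^2/x$ over $[x_0,X/2]\setminus E$ is at least $(1-o(1))\log X$. The double sum is therefore at least $(b-a-2\theta-o(1))\log X$, and we let $\theta\to0$.
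\end{proof}

The rest of the paper is devoted to Theorem \ref{quant}.

\section{Using a bilinear decomposition}\label{sec:dec}

Let $L,U,w,\eta,h$ be as in Theorem \ref{quant}. We may assume that $\eta$ is smaller than any given absolute constant, since otherwise the theorem is trivial. From $w\ge1$ and \eqref{hsize} we have
\begin{equation}\label{sizes}
1/\eta\le U\le L/6,
\end{equation}
so $U$ and $L$ are large. From now on we take
\begin{equation}\label{zdef}
s:=16\log(1/\eta),\qquad z:=e^{L/s}.
\end{equation}
Then $s\le16\log L\le\sqrt L$ and $V\asymp s/L$.

The letter $J$ will always denote an integer with $L\le J<L+U$. Put
\[ h_J:=h(e^J),\qquad \delta_J:=\frac{\eta h_J}{6e^J},\qquad \Delta_J:=\frac{2e^wh_J}{\eta e^J}. \]
These quantities satisfy
\begin{gather}
\delta_{J+1}\le e^{-1/2}\delta_J,\label{geom}\\
\Delta_J/\delta_J=\lambda,\qquad\text{where }\lambda:=12e^w/\eta^2\text{ and }1\le\log\lambda\ll sw,\label{ratio}\\
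8^sL^2e^{U-J}\le\delta_J\le\Delta_J\le e^{-J/2}.\label{range}
\end{gather}
Indeed, \eqref{geom} follows from regularity, and \eqref{ratio} is immediate. For \eqref{range} we use \eqref{hsize} together with $8^s/\eta\le U^{35}\le e^U/6$ and $2e^w/\eta\le2Le^{\eta L}\le e^{J/6}$.

Let $a$ and $b$ be arithmetic functions supported on the rough numbers greater than $1$, with $|a|,|b|\le1$. For each integer $j\ge0$, let $\alpha_j$ be the measure that places mass $a(m)/m$ at $\log m$ for every $m\in[e^j,e^{j+1})$. Define $\beta_k$ from $b$ in the same way, and put
\[ \mu^J:=\sum_{|j+k-J|\le1}\alpha_j*\beta_k. \]
We shall derive Theorem \ref{quant} from the next estimate.

\begin{thm}[Bilinear estimate]\label{bilinear}
For all such $a$ and $b$,
\[ \sum_J\int_{J-1}^{J+2}\bigl|\mu^J_{\delta_J}(v)-\mu^J_{\Delta_J}(v)\bigr|\,dv\ll s^3\eta^{1/4}\frac UL. \]
\end{thm}

This compares only two lengths. The intermediate lengths are handled by positivity.

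\begin{lem}\label{maximal}
Let $\mu$ be a finite non-negative measure on $\R$, and let $0<\eta\le1/2$ and $0<\delta\le\eta^2\Delta$. Let $I$ be an interval and $I'$ its $\Delta$-neighbourhood. For any $\eps>0$, the set of $v\in I$ with
\[ \sup_{\delta/\eta\le\ell\le\eta\Delta}|\mu_\ell(v)-\mu_\Delta(v)|>\eps \]
has Lebesgue measure
\[ \ll\frac1\eps\Bigl(\int_{I'}|\mu_\delta(v)-\mu_\Delta(v)|\,dv+\eta\,\mu(\R)\Bigr). \]
\end{lem}

\begin{proof}
Let $\delta/\eta\le\ell\le\eta\Delta$. By Fubini's theorem,
\[ \int_v^{v+\ell-\delta}\mu_\delta(y)\,dy\le\ell\,\mu_\ell(v)\le\int_{v-\delta}^{v+\ell}\mu_\delta(y)\,dy. \]
Both ranges of integration have length $(1+O(\eta))\ell$ and lie within $\eta\Delta$ of $v$. On them, $|\mu_\Delta(y)-\mu_\Delta(v)|$ is at most
\[ B(v):=\frac{\mu([v-\eta\Delta,v+\eta\Delta])+\mu([v+\Delta-\eta\Delta,v+\Delta+\eta\Delta])}{\Delta}. \]
So for $v\in I$ the supremum in the lemma is $\ll G(v)+B(v)+\eta\mu_\Delta(v)$, where $G$ is the Hardy--Littlewood maximal function of $|\mu_\delta-\mu_\Delta|1_{I'}$. Apply the weak type $(1,1)$ inequality to $G$, and Markov's inequality to $B+\eta\mu_\Delta$, whose integral is $5\eta\mu(\R)$.
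\end{proof}

We now show that Theorem \ref{bilinear} implies Theorem \ref{quant}. Let $a$ be the indicator function of the primes exceeding $z$, and let $b(m):=1/(1+\Omega(m))$ for rough $m>1$. The Dirichlet convolution $C:=a*b$ equals $\omega(n)/\Omega(n)$ at rough composite $n$, and vanishes elsewhere. Hence for $n>z$,
\begin{equation}\label{decomp}
1_{n\text{ prime}}=R(n)-C(n)-Z(n),
\end{equation}
where $0\le Z\le1$ and $Z$ is supported on the multiples of squares of primes exceeding $z$.

If $e^J\le x\le e^{J+1}$, then by regularity $[h(x),e^wh(x)]$ is contained in $\mathcal U_J:=[h_J,2e^wh_J]$. Put $\eps:=\eta^{1/10}/(20L)$. Say that such an $x$ is \emph{exceptional for $f$} if $|f[x,u]-f[x,u']|>3\eps$ for some $u,u'\in\mathcal U_J$. Since $\log x\le2L$, it suffices by \eqref{decomp} to show, for each $f\in\{R,Z,C\}$, that the exceptional $x$ have total logarithmic measure $O(\eta^{1/10}U)$.

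\emph{The functions $R$ and $Z$.} Apply Lemma \ref{maximal} to the measure with mass $f(n)$ at each positive integer $n\le e^{J+2}$, taking
\[ I=[e^J,e^{J+1}],\qquad\delta=e^J\delta_J,\qquad\Delta=e^J\Delta_J. \]
Then $\mathcal U_J\subset[\delta/\eta,\eta\Delta]$, and $L^2\le\delta\le\Delta\le e^{J/2}$ by \eqref{range}.

For $f=R$, the total mass is $O(e^Js/L)$ by \eqref{fund-upper}. We use Lemma \ref{rough} with $X=e^J/2$, so that $\sigma\ge s-1$ and $e^{-\sigma/8}\ll\eta^2$. Since $1/L\le\eta$, this gives
\[ \int_{I'}\bigl|R[x,\delta]-R[x,\Delta]\bigr|\,dx\ll e^J\Bigl(\frac{s^{1/2}}{L^{3/2}}+\frac{\eta s}L\Bigr)\ll e^J\frac{s\eta^{1/2}}L. \]
For $f=Z$, the total mass is $O(e^J/z)=O(e^J\eta/L)$, because $z\ge e^{\sqrt L}$. The integral in Lemma \ref{maximal} is at most twice the total mass.

In both cases, the exceptional $x\in[e^J,e^{J+1}]$ have logarithmic measure $O(s\eta^{1/2-1/10})$. The sum over the $U$ values of $J$ is acceptable.

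\emph{The function $C$.} The measure $\mu^J$ is non-negative, and on the interval $(J,J+2)$ it has mass exactly $C(n)/n$ at each point $\log n$. Since $C\le R$,
\[ \mu^J(\R)\le\sum_{e^{J-1}\le n<e^{J+3}}\frac{R(n)}n\ll\frac sL. \]
Let $e^J\le x\le e^{J+1}$ and $u\in\mathcal U_J$. Then $\ell:=\log(1+u/x)$ lies in $[\delta_J/\eta,\eta\Delta_J]$, and
\[ \mu^J_\ell(\log x)=(1+O(u/x))\,C[x,u]=C[x,u]+O(e^{-J/2}). \]
The error term is less than $\eps/2$. We apply Lemma \ref{maximal} to $\mu^J$, with $I=[J,J+1]$, $\delta=\delta_J$ and $\Delta=\Delta_J$, and sum over $J$ using Theorem \ref{bilinear}. The exceptional $x$ have total logarithmic measure
\[ \ll\frac L{\eta^{1/10}}\Bigl(s^3\eta^{1/4}\frac UL+\eta s\frac UL\Bigr)\ll s^3\eta^{3/20}U\ll\eta^{1/10}U. \]

Theorem \ref{quant} follows, and our task is now to prove Theorem \ref{bilinear}.

\section{Transferring between scales}

We keep the notation of Section \ref{sec:dec}, with $a$ and $b$ again arbitrary. The Fourier transforms of $\alpha_j$ and $\beta_k$ are the Dirichlet polynomials
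\[ A_j(t):=\sum_{e^j\le m<e^{j+1}}\frac{a(m)}{m^{1+it}},\qquad B_k(t):=\sum_{e^k\le n<e^{k+1}}\frac{b(n)}{n^{1+it}}. \]
Put $\rho:=\eta^{1/4}$, so that $\rho L\ge L^{3/4}$ by \eqref{sizes}. Call a pair $(j,k)$ of non-negative integers \emph{unbalanced} if $|j-k|>\rho L$, and \emph{balanced} otherwise. The arithmetic input to Theorem \ref{bilinear} is the following bound.

\begin{thm}[Mean value estimate]\label{mvt}
Let $(j,k)$ be unbalanced, with $j+k\le2L$, and put $T_{j,k}:=e^{j+k}/(8^sL^2)$. Then for every $T\ge1$,
\[ \int_{-T}^T|A_j(t)B_k(t)|^2\,dt\ll\frac{s^4}{\rho^2L^4}\Bigl(1+\frac T{T_{j,k}}\Bigr). \]
\end{thm}

No cancellation is asserted here. What matters is that the bound does not grow with $T$ until $T$ reaches $T_{j,k}$, and that the power of $L$ is best possible. In this section we deduce Theorem \ref{bilinear} from it.

We first discard the balanced pairs. The measure $\alpha_j$ vanishes unless $e^{j+1}>z$, and then by \eqref{fund-upper} it has total variation $O(1/\log z)=O(s/L)$. The same holds for $\beta_k$. Each $\mu^J$ involves $O(\rho L)$ balanced pairs, and the $L^1$ norm of a short average of a measure is at most its total variation. So the balanced pairs contribute
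\begin{equation}\label{balanced}
\ll U\cdot\rho L\cdot\frac{s^2}{L^2}=s^2\eta^{1/4}\frac UL
\end{equation}
to the sum in Theorem \ref{bilinear}.

What is left of $\mu^J$ is $\gamma^{J-1}+\gamma^J+\gamma^{J+1}$, where
\[ \gamma^n:=\sum_{j\in\mathcal J_n}\alpha_j*\beta_{n-j},\qquad\mathcal J_n:=\{0\le j\le n:\ |n-2j|>\rho L\}. \]
The function $\gamma^n_\delta$ has Fourier transform $F_n(t)\Phi(t\delta)$, where
\[ F_n(t):=\sum_{j\in\mathcal J_n}A_j(t)B_{n-j}(t),\qquad\Phi(\xi):=\int_0^1e^{i\xi y}\,dy. \]
We have $|\Phi(\xi)-1|\le|\xi|$ and $|\Phi(\xi)|\le\min(1,2/|\xi|)$. So by Plancherel's theorem,
\begin{equation}\label{planch}
\int_\R|\gamma^n_{\delta_J}(v)-\gamma^n_{\Delta_J}(v)|^2\,dv\ll\int_\R|F_n(t)|^2W_J(t)\,dt,
\end{equation}
where
\[ W_J(t):=\min\Bigl(|t|\Delta_J,\ 1,\ \frac1{|t|\delta_J}\Bigr)^2. \]

Now comes the key step. The set $\mathcal J_n$ consists of two ranges of integers, given by $j<(n-\rho L)/2$ and by $j>(n+\rho L)/2$. Divide each range into $O(L/U)$ blocks $\mathcal I$ of at most $U$ consecutive integers. Applying the Cauchy--Schwarz inequality first across the blocks and then within each block, we get
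\[ |F_n(t)|^2\ll\frac LU\sum_{\mathcal I}\Bigl(\sum_{j\in\mathcal I}|A_j(t)|^2\Bigr)\Bigl(\sum_{j'\in\mathcal I}|B_{n-j'}(t)|^2\Bigr). \]
Multiply out, and write $k=n-j'$. Since $j$ and $j'$ belong to the same range, $|j-k|=|j+j'-n|>\rho L$, so $(j,k)$ is unbalanced. Also $|j+k-n|=|j-j'|\le U-1$, and no pair $(j,k)$ arises twice. Hence, whenever $|n-J|\le1$,
\begin{equation}\label{transfer}
|F_n(t)|^2\ll\frac LU\sum_{\substack{(j,k)\text{ unbalanced}\\|j+k-J|\le U}}|A_j(t)B_k(t)|^2.
\end{equation}

We insert \eqref{transfer} into \eqref{planch} and sum over $J$. This gives
\begin{equation}\label{Sdef}
\begin{split}
S&:=\sum_J\sum_{|n-J|\le1}\int_\R|\gamma^n_{\delta_J}(v)-\gamma^n_{\Delta_J}(v)|^2\,dv\\
&\ll\frac LU\sum_{\substack{(j,k)\text{ unbalanced}\\L-U\le j+k\le L+2U}}\int_\R|A_j(t)B_k(t)|^2\sum_{J\le j+k+U}W_J(t)\,dt.
\end{split}
\end{equation}

The saving comes from the fact that the weights $W_J$ overlap very little. By \eqref{geom}, for a given $t$ there are $O(\log\lambda)$ values of $J$ with $1/\lambda\le|t|\delta_J\le1$. By \eqref{geom} and \eqref{ratio}, the other values of $J$ contribute two geometric series, each with sum $O(1)$. Thus $\sum_JW_J(t)\ll sw$. On the other hand, \eqref{range} gives
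\[ \sum_{J\le j+k+U}W_J(t)\le\sum_{J\le j+k+U}\Bigl(\frac{e^{J-U}}{8^sL^2|t|}\Bigr)^2\ll\frac{T_{j,k}^2}{t^2}. \]
The innermost sum in \eqref{Sdef} is therefore $\ll sw\min(1,T_{j,k}^2/t^2)$.

Every pair in \eqref{Sdef} has $j+k\le2L$ by \eqref{sizes}. It also has $T_{j,k}\ge e^{L-U}/(8^sL^2)\ge1$, by \eqref{range} with $J=L$. Splitting the integral dyadically and using Theorem \ref{mvt} with $T=2^iT_{j,k}$, we find that each integral on the right of \eqref{Sdef} is
\[ \ll sw\sum_{i\ge0}4^{-i}\frac{s^4}{\rho^2L^4}(1+2^i)\ll\frac{s^5w}{\rho^2L^4}. \]
There are $O(LU)$ pairs, so $S\ll s^5w/(\rho^2L^2)$. Since $w=\eta U$, a last application of the Cauchy--Schwarz inequality yields
\[ \sum_J\sum_{|n-J|\le1}\int_{J-1}^{J+2}|\gamma^n_{\delta_J}(v)-\gamma^n_{\Delta_J}(v)|\,dv\ll(US)^{1/2}\ll\frac{s^{5/2}\eta^{1/2}}{\rho}\,\frac UL=s^{5/2}\eta^{1/4}\frac UL. \]
Together with \eqref{balanced}, this proves Theorem \ref{bilinear}. Only Theorem \ref{mvt} is still outstanding.

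\section{Counting nearby products}

In this section we prove Theorem \ref{mvt}. By symmetry we may assume that $j<k$. Put $M:=e^j$ and $N:=e^k$, so that $N/M>e^{\rho L}$. We may also assume that $eM>z$, as otherwise $A_j$ vanishes. By \eqref{fund-upper}, the intervals $[M,eM)$ and $[N,eN)$ then contain $O(Ms/L)$ and $O(Ns/L)$ rough numbers respectively.

The function $\bigl(\sin(t/2T)/(t/2T)\bigr)^2$ is non-negative, and it is $\gg1$ on $[-T,T]$. Its Fourier transform is $O(T)$ and is supported on $[-1/T,1/T]$. Inserting this function and expanding the square, we obtain
\begin{equation}\label{fejer}
\int_{-T}^T|A_j(t)B_k(t)|^2\,dt\ll\frac T{(MN)^2}\sum_{|r|\le K}\mathcal N(r),\qquad K:=\frac{e^2MN}T.
\end{equation}
Here $\mathcal N(r)$ is the number of solutions of
\begin{equation}\label{det}
mn-m'n'=r
\end{equation}
in rough numbers $m,m'\in[M,eM)$ and $n,n'\in[N,eN)$.

Consider first $r=0$. The product $mn$ is rough and at most $e^{3L}$. It therefore has at most $3s$ prime factors, and at most $8^s$ divisors. Hence $\mathcal N(0)\ll8^sMNs^2/L^2$, and the contribution of $r=0$ to the right side of \eqref{fejer} is
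\begin{equation}\label{diag}
\ll\frac{8^ss^2T}{MNL^2}=\frac{s^2}{L^4}\cdot\frac T{T_{j,k}}.
\end{equation}

Now let $r\ne0$. Fix $m$ and $m'$, and let $g$ be their greatest common divisor. There are no solutions unless $r=gr'$ with $r'$ an integer. In that case the integer solutions of \eqref{det} are
\[ n=n_0+\frac{m'}gy,\qquad n'=n_0'+\frac mgy\qquad(y\in\mathbb Z), \]
for some $n_0,n_0'$. The condition $n\in[N,eN)$ confines $y$ to an interval of length $eNg/M$, and this length exceeds
\[ z_0:=\min(z,e^{\rho L}). \]

Let $p\le z_0$. As $m$ and $m'$ are rough, each of the conditions $p\mid n$ and $p\mid n'$ picks out exactly one class of $y$ modulo $p$. If the two classes coincide, then $p\mid r$ by \eqref{det}, and so $p\mid r'$ because $g$ is rough. By \eqref{fund-upper}, the number of $y$ for which $n$ and $n'$ are both rough is
\[ \ll\frac{Ng}{M\log^2z_0}\cdot\frac{|r'|}{\varphi(|r'|)}. \]
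The function $q/\varphi(q)$ has bounded averages, so the sum of this over $0<|r'|\le K/g$ is $O(NK/(M\log^2z_0))$. There are $O(M^2s^2/L^2)$ choices of $m$ and $m'$, and $\log z_0\ge\rho L/s$. The terms $r\ne0$ thus contribute
\[ \ll\frac T{(MN)^2}\cdot\frac{M^2s^2}{L^2}\cdot\frac{NKs^2}{M\rho^2L^2}\ll\frac{s^4}{\rho^2L^4} \]
to the right side of \eqref{fejer}. Adding \eqref{diag} gives Theorem \ref{mvt}. This completes the proofs of Theorems \ref{chain}--\ref{bilinear} and of Corollary \ref{pairs}.

\end{document}
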